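\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{\mathbf S}
\newcommand{\C}{\mathcal C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\begin{document}

\title{The Convex Bodies of Constant $k$-Brightness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all convex bodies in Euclidean $n$-space whose
$k$-dimensional projections have constant volume, for $2\le k\le n-3$.
No regularity is assumed. When the support function is $\C^2$, these
bodies are exactly those bounded by canal hypersurfaces whose radii at
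opposite normals have a constant sum of $k$th powers. In contrast to
the classical examples of Blaschke and Firey, they may be real analytic
and have no symmetries at all. We also show that no smooth, positively
curved, centrally symmetric body is determined by its $k$th projection
function. The proofs combine Klain's theorem on even valuations with a
Lefschetz property of double forms, which produces a functional calculus
for Codazzi tensors and makes the brightness equation linear.
\end{abstract}


\maketitle

\section{Introduction}\label{sec:intro}

Blaschke \cite{blaschke} found a convex body in $\R^3$, other than a
ball, whose shadows all have the same area. Firey \cite{firey}
constructed nonspherical bodies in $\R^n$ whose $k$-dimensional
projections all have the same volume, for each $k$. Such bodies are said
to have constant $k$-brightness, or constant outer $k$-measure. For
$k=1$ and $k=n-1$ they have classical descriptions: the support function
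in the first case, and the surface area measure in the second, must have
constant even part. For intermediate $k$ the condition is overdetermined,
and the problem of describing its solutions has remained open. We solve
it for $2\le k\le n-3$.

Let $K\subset\R^n$ be a convex body, that is, a compact convex set with
interior points. Its \emph{$k$th projection function} assigns to each
$k$-dimensional subspace $E$ the volume $\vol_k(K|E)$ of the orthogonal
projection of $K$. We say that $K$ has \emph{$k$-brightness $a$} if this
function is $a$ times that of the unit ball. By scaling it is enough to
consider $a=1$. Let $g$ be the metric of $\Sph^{n-1}$, and for a function
$h$ on $\Sph^{n-1}$ put
$$
L_h\coloneqq\nabla^2h+hg.
$$
If $h$ is the support function of $K$, the eigenvalues of $L_h$ are the
principal radii of curvature of $K$. A symmetric bilinear form is
\emph{quasi-umbilical} if it equals $\lambda g+N$ with $\rank N\le1$. For
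$n\ge4$ this decomposition is unique. A function $h$ is quasi-umbilical
if $L_h$ is so almost everywhere. We call $p\in\C^{1,1}(\Sph^{n-1})$
\emph{$k$-admissible} if it is odd and quasi-umbilical, and at almost
every point $|\tr(L_p|_V)|\le k$ for all $k$-dimensional tangent
subspaces $V$. The last condition only limits the size of $p$.

\begin{theorem}\label{thm:general}
Let $2\le k\le n-3$. For every $k$-admissible function $p$, with
$L_p=\rho g+N$, there is a convex body $K_p\subset\R^n$ whose support
function $h$ belongs to $W^{2,1}(\Sph^{n-1})$ and satisfies
\begin{equation}\label{eq:root}
L_h=(1+\rho)^{\frac1k}\,g+\tfrac1k(1+\rho)^{\frac1k-1}N,
\end{equation}
where the right side is read as $0$ if $\rho=-1$. A convex body has
$k$-brightness $1$ if and only if it is a translate of some $K_p$. The
body determines $p$ up to a linear function.
\end{theorem}

For bodies with $\C^2$ support function this result takes a geometric
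form. By a \emph{hypersphere} we mean a round $(n-2)$-sphere of positive
radius in $\Sph^{n-1}$. We call such a body $K$ a \emph{canal body} if every
$u\in\Sph^{n-1}$ at which the principal radii are not all equal lies on a
hypersphere $\Sigma$ with the following property: for some $c\in\R^n$
and $r\ge0$, the point of $\partial K$ with outward normal $v$ is $c+rv$,
for all $v\in\Sigma$. So, away from its umbilics, $\partial K$ is an
envelope of spheres, each of which touches it along a whole
$(n-2)$-sphere. At every $u$, a canal body has a principal radius
$\lambda(u)$ of multiplicity at least $n-2$.

\begin{theorem}\label{thm:canal}
Let $2\le k\le n-3$. A convex body $K\subset\R^n$ with $\C^2$ support
function has $k$-brightness $1$ if and only if it is a canal body and
$$
\lambda(u)^k+\lambda(-u)^k=2
\qquad\text{for all }u\in\Sph^{n-1}.
$$
\end{theorem}

Both theorems come from the identity
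$$
(\lambda g+N)^k=g^{k-1}\bigl(\lambda^kg+k\lambda^{k-1}N\bigr)
$$
in the algebra of double forms. In suitable degrees, powers of $g$ may be
cancelled in this algebra. We deduce that if $\lambda g+N$ satisfies the
Codazzi equations, then so does $\varphi(\lambda)g+\varphi'(\lambda)N$,
for every $\C^1$ function $\varphi$, even when $\lambda$ is merely
measurable (Section~\ref{sec:codazzi}). Next we express constant
$k$-brightness as a pointwise equation for $L_h^k$, whose nondegenerate
solutions are quasi-umbilical (Section~\ref{sec:equation}). The choices
$\varphi(t)=t^k$ and $\varphi(t)=t^{1/k}$ then lead from $K$ to $p$ and
back, which gives Theorem~\ref{thm:general} (Section~\ref{sec:general}).
For Theorem~\ref{thm:canal} we use functions $\varphi$ which vanish near
one value of $\lambda$, in place of the third derivatives on which the
classical theory of canal hypersurfaces relies (Section~\ref{sec:canal}).

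In Section~\ref{sec:examples} we give two applications of the same
identity, valid for all $k$. There are real analytic bodies of constant
$k$-brightness with trivial symmetry group (Theorem~\ref{thm:examples}).
Moreover, a centrally symmetric body with a $\C^2$ positively curved
piece of boundary always shares its $k$th projection function with a
body which has no center (Theorem~\ref{thm:nonunique}).

The examples of Blaschke and Firey are bodies of revolution. The closest
structural result that we know is due to Howard and Hug
\cite[Prop.~1.5]{howard-hug1}, who built on ideas of Haab \cite{haab}:
for $2\le k\le n-3$, a $\C^2$ positively curved body of constant
$k$-brightness has a pair of opposite umbilics. The pointwise equation of
Section~\ref{sec:equation} is also theirs \cite{howard-hug1,howard-hug2};
see also \cite{hug2009}. An unpublished manuscript of Goodey and Howard
on smooth bodies of constant $k$-brightness has been mentioned in the
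literature, but we have not seen it. That smooth quasi-umbilical
hypersurfaces are envelopes of spheres goes back to Cartan \cite{cartan};
see \cite{docarmo-dajczer-mercuri}. For other work on projection
functions, see \cite{chakerian-groemer,gardner,gardner-volcic,gsw}.

\begin{note}
Our classification leaves out one intermediate value, $k=n-2$. When
$n\ge5$, the conditions in Theorems~\ref{thm:general} and~\ref{thm:canal}
are still sufficient for this $k$, by the same proofs. We do not know
whether they are necessary.
\end{note}

\section{Codazzi Tensors}\label{sec:codazzi}

We write $d\coloneqq n-1$. A \emph{double form} of bidegree $(i,j)$ on a
$d$-dimensional Euclidean space $T$ is an element of
$\Lambda^iT^*\otimes\Lambda^jT^*$. Double forms are multiplied by taking
the exterior product in each factor. Symmetric bilinear forms have
bidegree $(1,1)$ and commute with one another, and all their products and
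powers below are taken in this sense. If $A$ is such a form, then
$A^k=k!\,\Lambda^kA$. In particular $N^2=0$ when $\rank N\le1$, and
therefore
\begin{equation}\label{eq:power}
(\lambda A+N)^k=A^{k-1}\bigl(\lambda^kA+k\lambda^{k-1}N\bigr).
\end{equation}
Let $\mathcal B_k$ be the span of all products of $k$ symmetric bilinear
forms.

\begin{lemma}[Kulkarni \cite{kulkarni}, Labbi \cite{labbi}]\label{lem:algebra}
\leavevmode
\begin{enumerate}
\item[(i)] If $i+j+m\le d$, then multiplication by $g^m$ is injective on
double forms of bidegree $(i,j)$.
\item[(ii)] If $M\in\mathcal B_k$, and $MA_1\cdots A_{d-k}=0$ for all
symmetric bilinear forms $A_i$, then $M=0$.
\end{enumerate}
\end{lemma}

Part (i) is the linear hard Lefschetz theorem. For (ii), take
$A_i=\xi_i\otimes\xi_i$ with $\xi_i$ orthonormal. Then the hypothesis says
that all sectional curvatures of $M$ vanish, and these determine $M$,
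since it is symmetric and satisfies the first Bianchi identity.

On $\Sph^d$, let $D$ be the exterior covariant derivative of double forms
with respect to the first factor. It obeys the Leibniz rule, and $Dg=0$.
A field of double forms is \emph{closed} if $D$ annihilates it in the
sense of distributions. For a field of symmetric bilinear forms, this is
the Codazzi equation. For a function $h$ on $\Sph^d$ we set
$$
x_h(u)\coloneqq\nabla h(u)+h(u)u.
$$
This is the gradient of the $1$-homogeneous extension of $h$, and
$dx_h=L_h$. So $L_h=0$ exactly when $h$ is linear.

\begin{lemma}\label{lem:potential}
Let $n\ge3$. A bounded measurable field $A$ of symmetric bilinear forms on
$\Sph^d$ is closed if and only if $A=L_h$ for some $h\in\C^{1,1}$. A
product of such closed fields is closed.
\end{lemma}

\begin{proof}
Regard $A$ as a $1$-form $\theta$ with values in $u^\perp\subset\R^n$.
The tangential part of $d\theta$ is $DA$, and its normal part vanishes
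because $A$ is symmetric. Hence $L_h=dx_h$ is closed. Conversely, if
$DA=0$, then $\theta=dx$ for a Lipschitz map $x\colon\Sph^d\to\R^n$, since
$\Sph^d$ is simply connected. Let $h\coloneqq\langle x,u\rangle$. As
$\langle dx,u\rangle=0$, the gradient of $h$ is the tangential part of
$x$. So $h\in\C^{1,1}$ and $x_h=x$.

Products of smooth closed fields are closed by the Leibniz rule. In
general, convolve each factor with an approximate identity on $SO(n)$.
The resulting fields are smooth, closed and uniformly bounded, and they
converge in $L^1$. So their products converge in $L^1$ too.
\end{proof}

We will use the following developability theorem.

\begin{lemma}[Kirchheim \cite{kirchheim}, Pakzad \cite{pakzad}]\label{lem:developable}
Let $f$ be a $\C^{1,1}$ function on a disk in $\R^2$, with
$\det\nabla^2f=0$ almost everywhere. Then for each point of the disk,
$\nabla f$ is constant either near that point or on a chord of the disk
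through it.
\end{lemma}

\begin{lemma}\label{lem:rank-one}
Let $n\ge3$ and $h\in\C^{1,1}(\Sph^d)$. If $\rank L_h\le1$ almost
everywhere, then $L_h=0$.
\end{lemma}

\begin{proof}
Extend $h$ homogeneously. By Fubini's theorem, its restriction to almost
every $3$-dimensional subspace satisfies the same hypothesis. If these
restrictions are linear, then $h$ is linear by continuity. So we may
assume that $n=3$.

Put $f(y)\coloneqq h(y,1)$ for $y\in\R^2$, and apply
Lemma~\ref{lem:developable} on larger and larger disks. It follows that
each point near which $\nabla f$ is not constant lies on a line along
which $\nabla f$ is constant. Any two such lines carry the same value of
$\nabla f$. This is clear if they meet. If they are parallel, the
corresponding great semicircles have a common endpoint, at which $x_h$ is
continuous. Thus $\nabla f$ takes only countably many values, and so it is
constant. Hence $L_h=0$ on the upper hemisphere, and likewise on every
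open hemisphere.
\end{proof}

The next result is our main tool.

\begin{proposition}\label{prop:calculus}
Let $n\ge5$, and let $h\in\C^{1,1}(\Sph^d)$ be quasi-umbilical, with
$L_h=\lambda g+N$.
\begin{enumerate}
\item[(i)] For every $\varphi\in\C^1(\R)$ there is $h_\varphi\in\C^{1,1}$
with $L_{h_\varphi}=\varphi(\lambda)g+\varphi'(\lambda)N$.
\item[(ii)] For every $r\in\R$, we have $N=0$ almost everywhere on
$\{\lambda=r\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_j\coloneqq\lambda^jg+j\lambda^{j-1}N$. The fields $A_0=g$ and
$A_1=L_h$ are closed. Since $N^2=0$,
$$
A_1A_j=gA_{j+1}.
$$
If $A_j$ is closed, then so is the left side, by
Lemma~\ref{lem:potential}, and thus $g\,DA_{j+1}=0$. Now $DA_{j+1}$ has
bidegree $(2,1)$, and $d\ge4$. By Lemma~\ref{lem:algebra}(i),
multiplication by $g$ has a smooth left inverse in this bidegree, so
$DA_{j+1}=0$. By induction, $\varphi(\lambda)g+\varphi'(\lambda)N$ is
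closed for every polynomial $\varphi$. As $\lambda$ and $N$ are bounded,
the same follows for all $\varphi\in\C^1$ by approximation. This gives (i).

For (ii), take $\eta\in\C_c^\infty(\R)$ with $\eta'(0)=1$, and apply (i)
to $\varphi_j(t)\coloneqq\eta(j(t-r))/j$. As $j\to\infty$, the
corresponding fields converge boundedly to $\mathbf 1_{\{\lambda=r\}}N$,
which is therefore closed. By Lemmas~\ref{lem:potential}
and~\ref{lem:rank-one}, it vanishes.
\end{proof}

\section{The Brightness Equation}\label{sec:equation}

For a convex body $K$ with support function $h$ we write $L_K$ for $L_h$.
By Aleksandrov's theorem, $L_K$ exists pointwise almost everywhere, and it
is positive semidefinite. The tangent spaces of $\Sph^d$ at $u$ and $-u$
are both $u^\perp$. So for a function or a field of bilinear forms $A$ we
may set $A^-(u)\coloneqq A(-u)$. Then $L_{-K}=L_K^-$.

We use mixed volumes $V$ and mixed area measures $S$ as in
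\cite{schneider}, and identify double forms of bidegree $(d,d)$ with
numbers by sending $g^d$ to $1$. The absolutely continuous part of the
surface area measure of $K$ has density $\det L_K=L_K^d$; see
\cite{howard-hug2,hug1999}. By polarization,
\begin{equation}\label{eq:density}
S(K_1,\dots,K_d,\cdot)_{\mathrm{ac}}=L_{K_1}\cdots L_{K_d}\,du.
\end{equation}
The restriction of $S(K_1,\dots,K_d,\cdot)$ to an open set depends only on
the restrictions of the support functions, modulo linear functions. It is
absolutely continuous when these are locally $\C^{1,1}$.

The first half of the next lemma is essentially contained in
\cite{howard-hug1,howard-hug2}. We derive it from Klain's theorem
\cite{klain}: a continuous, translation invariant, even valuation which
is homogeneous of degree $m$ is zero if it vanishes on all
$m$-dimensional compact convex sets.

\begin{lemma}\label{lem:equation}
Let $1\le k\le d$. If $K$ and $K_0$ have the same $k$th projection
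function, then for every tuple $\mathbf C$ of $d-k$ convex bodies
\begin{equation}\label{eq:measures}
S(K[k],\mathbf C,\cdot)+S(-K[k],\mathbf C,\cdot)
=S(K_0[k],\mathbf C,\cdot)+S(-K_0[k],\mathbf C,\cdot),
\end{equation}
and almost everywhere
\begin{equation}\label{eq:pointwise}
L_K^k+(L_K^-)^k=L_{K_0}^k+(L_{K_0}^-)^k.
\end{equation}
Conversely, let $\Sph^d$ be the union of open sets $U=-U$ and $U'=-U'$.
Suppose that on $U$ the support functions of $K$ and $K_0$ are locally
$\C^{1,1}$ and satisfy \eqref{eq:pointwise}, while on $U'$ their
difference is locally linear. Then $K$ and $K_0$ have the same $k$th
projection function.
\end{lemma}

\begin{proof}
Let $\Psi_K(C)\coloneqq V(K[k],C[n-k])+V(-K[k],C[n-k])$. This is an even
valuation in $C$. If $E$ is a $k$-dimensional subspace and
$C\subset E^\perp$, then by \cite[Thm.~5.3.1]{schneider}
$$
\tbinom nk\Psi_K(C)=2\vol_k(K|E)\vol_{n-k}(C).
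$$
So, by Klain's theorem, the projection functions agree if and only if
$\Psi_K=\Psi_{K_0}$. By polarization this is equivalent to
\eqref{eq:measures}, because differences of support functions are dense
in $\C(\Sph^d)$.

Apply \eqref{eq:density} to \eqref{eq:measures}, with the bodies $C_i$ of
$\mathbf C$ taken from a countable dense family of ellipsoids. At any given
$u$, the forms $L_{C_i}(u)$ are dense among the positive definite ones.
Thus Lemma~\ref{lem:algebra}(ii) yields \eqref{eq:pointwise}. Under the
converse hypotheses, \eqref{eq:measures} holds on $U$ and on $U'$ when the
$C_i$ have smooth support functions. By weak continuity it then holds for
all $\mathbf C$.
\end{proof}

\begin{lemma}\label{lem:pointwise}
Let $2\le k\le d-2$, and let $X$, $Y$ be positive semidefinite forms on
$\R^d$ with $X^k+Y^k=2g^k$. Then $X^k=0$, or $X$ is quasi-umbilical.
\end{lemma}

\begin{proof}
View $X$ and $Y$ as operators, so that $\Lambda^kX+\Lambda^kY=2$. Let
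$x_1,\dots,x_d$ be the eigenvalues of $X$, and write
$x_I\coloneqq\prod_{i\in I}x_i$.

Suppose that $\rank Y\le k$. Then $\rank\Lambda^kY\le1$, so $x_I=2$ for
all $k$-element sets $I$, with at most one exception. Given $i\ne j$,
there are at least two $(k-1)$-element sets $J$ which avoid $i$ and $j$.
For one of them $x_Jx_i=x_Jx_j=2$. Hence $X$ is a multiple of $g$.

Now suppose that $\rank Y>k$. We claim that $X$ and $Y$ commute. A
positive semidefinite Hermitian operator of rank greater than $k$ is
determined by its $k$th exterior power. Indeed, that power determines its
range, and on this range the quotient of two such operators is
diagonalizable, with positive eigenvalues any $k$ of which have product
$1$. Since $\Lambda^kY=2-\Lambda^kX$, the operators $e^{itX}Ye^{-itX}$,
$t\in\R$, have the same $k$th exterior power as $Y$. So they equal $Y$,
and the claim follows.

Let $z_i\coloneqq(x_i,y_i)\in\R^2$ be the joint eigenvalues. For $|J|=k-1$,
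all points $z_i$ with $i\notin J$ lie on the line
$$
\ell_J\coloneqq\{(x,y):x_Jx+y_Jy=2\}.
$$
As $k-1\le d-3$, any three of the $z_i$ are collinear. If $X$ is not
quasi-umbilical then, since $d\ge4$, there are distinct indices $i,j,a,b$
with $x_i\ne x_j$ and $x_a\ne x_b$. The line $\ell$ through $z_a$ and $z_b$
contains all the joint eigenvalues. Choose a $(k-2)$-element set $J$ which
avoids these four indices. Then
$\ell_{J\cup\{i\}}=\ell=\ell_{J\cup\{j\}}$. So $x_Jx_i=x_Jx_j$, which
means that $x_J=0$. Thus $\ell$ is horizontal, and all $y_m$ have a common
value $y$. Taking $I\supset J$ in $x_I+y^k=2$, we get $y^k=2$. Hence
$x_I=0$ for every $I$, that is, $X^k=0$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

Let $B$ be the unit ball and $S_k(K,\cdot)\coloneqq S(K[k],B[d-k],\cdot)$.
We will match $K$ with $p$ by means of the relation
\begin{equation}\label{eq:area}
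S_k(K,\cdot)=\Bigl(1+\frac{\tr L_p}{d}\Bigr)du
=\Bigl(1+p+\frac{\Delta p}{d}\Bigr)du.
\end{equation}
By the theorem of Aleksandrov, Fenchel and Jessen
\cite[Cor.~8.1.4]{schneider}, the left side determines the convex body $K$
up to translation. The right side determines $p$ up to a linear function.
So Theorem~\ref{thm:general} is a consequence of the next two
propositions.

\begin{proposition}\label{prop:necessity}
If $2\le k\le n-3$ and $K$ has $k$-brightness $1$, then \eqref{eq:area}
holds for some $k$-admissible function $p$.
\end{proposition}

\begin{proof}
Put $L\coloneqq L_K$. By Lemma~\ref{lem:equation}, with $K_0=B$,
\begin{equation}\label{eq:brightness}
L^k+(L^-)^k=2g^k
\qquad\text{and}\qquad
S_k(K,\cdot)\le2\,du.
\end{equation}
In particular $L^k$ is bounded, although $L$ need not be.

We first show that $L^k$ is closed. Let $K_j\to K$ be convex bodies with
smooth support functions. The fields $L_{K_j}^k$ are closed and positive
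semidefinite, and their traces are a fixed multiple of the densities of
$S_k(K_j,\cdot)$. So a subsequence converges weakly to a closed, positive
semidefinite, $\mathcal B_k$-valued measure $M$, whose trace is a multiple
of $S_k(K,\cdot)$. By \eqref{eq:brightness}, $M$ has a bounded density,
which we also call $M$. If $C_1,\dots,C_{d-k}$ are ellipsoids, weak
continuity of mixed area measures shows that $S(K[k],\mathbf C,\cdot)$ has
density $ML_{C_1}\cdots L_{C_{d-k}}$. Comparison with \eqref{eq:density}
gives
$$
(M-L^k)L_{C_1}\cdots L_{C_{d-k}}=0
$$
almost everywhere. As in the proof of Lemma~\ref{lem:equation}, it follows
that $L^k=M$. So $L^k$ is closed.

By Lemma~\ref{lem:pointwise} and \eqref{eq:power}, at almost every point
$$
L^k=g^{k-1}A
$$
for a quasi-umbilical form $A$, which is $0$ where $L^k=0$. By
Lemma~\ref{lem:algebra}(i), $A$ depends linearly on $L^k$. Hence $A$ is
bounded and measurable, and $A+A^-=2g$. Furthermore $g^{k-1}DA=0$. Since
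$2+1+(k-1)\le d$, the same lemma gives $DA=0$. By
Lemma~\ref{lem:potential}, $A-g=L_p$ for some $p\in\C^{1,1}$. The even
function $p+p^-$ is linear, so $p$ is odd. For each $k$-dimensional
tangent subspace $V$,
$$
1+\tfrac1k\tr(L_p|_V)=\tfrac1k\tr(A|_V)=\det(L|_V)\in[0,2].
$$
Thus $p$ is $k$-admissible. Lastly, $S_k(K,\cdot)$ is absolutely
continuous, with density $L^kg^{d-k}=Ag^{d-1}=\tr A/d$. This is
\eqref{eq:area}.
\end{proof}

\begin{proposition}\label{prop:sufficiency}
Let $n\ge5$, $2\le k\le n-2$, and $p$ be $k$-admissible. Then there is a
convex body $K$ of $k$-brightness $1$, with support function in $W^{2,1}$,
which satisfies \eqref{eq:root} and \eqref{eq:area}.
\end{proposition}

\begin{proof}
Write $A\coloneqq g+L_p=\sigma g+N$ and $\nu\coloneqq\tr N$, so that
$\sigma=1+\rho$. Apply the admissibility inequality to a subspace $V$ in
the kernel of $N$, and to one which contains the range of $N$. We obtain
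\begin{equation}\label{eq:signs}
\sigma\ge0,\qquad k\sigma+\nu\ge0.
\end{equation}
For $0<\varepsilon\le1$, Proposition~\ref{prop:calculus}(i) provides
$h_\varepsilon\in\C^{1,1}$ with
$$
L_{h_\varepsilon}
=(\sigma+\varepsilon)^{\frac1k}g
+\tfrac1k(\sigma+\varepsilon)^{\frac1k-1}N.
$$
This field is positive definite by \eqref{eq:signs}. So $h_\varepsilon$ is
the support function of a convex body $K_\varepsilon$. By \eqref{eq:power},
$$
L_{h_\varepsilon}^k=g^{k-1}(A+\varepsilon g).
$$
Since $A+A^-=2g$, Lemma~\ref{lem:equation} shows that $K_\varepsilon$ has
$k$-brightness $1+\varepsilon$. Moreover $S_k(K_\varepsilon,\cdot)$ has
density $\tr A/d+\varepsilon$.

Next we bound the diameter of $K_\varepsilon$. Let $e$ be the direction of
a longest chord, $E$ be a $k$-dimensional subspace of $e^\perp$, and
$\kappa$ be the volume of the unit $k$-ball. By the Loomis--Whitney
inequality, some hyperplane $F$ of $E$ has
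$\vol_{k-1}(K_\varepsilon|F)\ge\kappa^{(k-1)/k}$. The Steiner symmetral of
$K_\varepsilon|(F+\R e)$ about $F$ contains a double cone over
$K_\varepsilon|F$ of total height $\diam(K_\varepsilon)$. Therefore
$$
\tfrac1k\diam(K_\varepsilon)\,\kappa^{(k-1)/k}
\le\vol_k\bigl(K_\varepsilon|(F+\R e)\bigr)\le2\kappa.
$$
So, along a sequence $\varepsilon\to0$, translates of $K_\varepsilon$
converge to a compact convex set $K$. All $k$-dimensional projections of
$K$ have volume $\kappa$. In particular $K$ lies in no hyperplane. By weak
continuity, it satisfies \eqref{eq:area}.

It remains to show that $L_{h_\varepsilon}$ converges in $L^1$ to the right
side of \eqref{eq:root}. The term $(\sigma+\varepsilon)^{1/k}g$ converges
uniformly. On $\{\sigma=0\}$ we have $N=0$ almost everywhere, by
Proposition~\ref{prop:calculus}(ii). On $\{\sigma>0\}$ the function
$(\sigma+\varepsilon)^{1/k-1}|\nu|$ increases as $\varepsilon$ decreases.
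It is uniformly bounded where $\nu<0$, by \eqref{eq:signs}. Its integral
is then bounded as well, because
$\int\tr L_{h_\varepsilon}=d\int h_\varepsilon$ is controlled by
$\diam(K_\varepsilon)$. The monotone convergence theorem now gives the
result.
\end{proof}

\section{Proof of Theorem \ref{thm:canal}}\label{sec:canal}

In this section $n\ge5$, and $h\in\C^2(\Sph^d)$ is quasi-umbilical. By
continuity, $L_h=\lambda g+N$ everywhere, with $\lambda$ and $N$
continuous. Let
$$
x\coloneqq x_h,\qquad
c(u)\coloneqq x(u)-\lambda(u)u,\qquad
z\coloneqq(c,\lambda)\colon\Sph^d\to\R^n\times\R.
$$
Thus $z$ records the center and the radius of a sphere of curvature. Let
$\Omega\coloneqq\{N\ne0\}$. A \emph{leaf} is a connected component of a
level set of $z|_\Omega$. Our aim is to show that the leaves are
hyperspheres.

\begin{lemma}\label{lem:center}
$z$ is constant on each connected subset of a level set of $\lambda$.
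\end{lemma}

\begin{proof}
Let $C\subset\{\lambda=r\}$ be connected. Choose $\varphi_j\in\C^1(\R)$
which vanish near $r$, and satisfy $0\le\varphi_j'\le1$ and
$\varphi_j'\to1$ on $\R\setminus\{r\}$. Let $x_j\coloneqq x_{h_{\varphi_j}}$,
with $h_{\varphi_j}$ as in Proposition~\ref{prop:calculus}(i). Then $dx_j=0$
on a neighborhood of $C$, so we may assume that $x_j=0$ on $C$. The maps
$x_j$ are uniformly Lipschitz. By Proposition~\ref{prop:calculus}(ii),
$dx_j\to L_h-rg$ almost everywhere. Hence $x_j$ converges uniformly to a
map which differs from $x-ru$ by a constant. So $x-ru$ is constant on $C$.
\end{proof}

Fix $u_0\in\Omega$, and let $e$ be a unit vector in the range of $N(u_0)$.
Orthogonal projection onto $u_0^\perp$ gives coordinates
$(y,t)\in\R^{d-1}\times\R$ near $u_0$, with $t=\langle u,e\rangle$. Put
$$
f_r(u)\coloneqq\langle x(u)-ru,e\rangle.
$$
For $r=\lambda(u_0)$, the differential of $f_r$ at $u_0$ is a nonzero
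multiple of $dt$. So there is a \emph{box}
$Q\coloneqq\{|y|<\delta,\ |t|<\delta\}\subset\Omega$ on which
$|\partial_tf_r|$ is bounded below and
$|\partial_yf_r|\le|\partial_tf_r|/10$, for all $r\in\lambda(Q)$. Let
$Q'\coloneqq Q\cap\{|t|<\delta/2\}$. For $v\in Q'$, the set
$$
G_v\coloneqq\{u\in Q:f_{\lambda(v)}(u)=f_{\lambda(v)}(v)\}
$$
is a $\C^1$ graph over the whole disk $|y|<\delta$, and it depends
continuously on $v$. It contains every $u\in Q$ with $z(u)=z(v)$.

\begin{lemma}\label{lem:plaque}
For each $v\in Q'$, $z$ is constant on $G_v$, and $G_v$ is an open subset
of a hypersphere.
\end{lemma}

\begin{proof}
By continuity, it suffices to prove the first assertion for a dense set
of $v$. By Proposition~\ref{prop:calculus}(ii), any ball in $Q'$ contains
points $v_1,v_2$ with $\lambda(v_1)<r<\lambda(v_2)$ for some $r$. The
relatively closed set $\{\lambda=r\}$ separates $v_1$ from $v_2$ in $Q$.
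Since $Q$ is homeomorphic to $\R^d$, one of its components $C$ separates
them, by the Phragm\'en--Brouwer property \cite[Chap.~II]{wilder}. Let $v$
be a point of $C$ on the segment $v_1v_2$. By Lemma~\ref{lem:center}, $z$
is constant on $C$, so $C\subset G_v$. No proper subset of $G_v$ separates
$Q$. Hence $C=G_v$, as required.

For the second assertion, let $v_j\to v$ with $v_j\notin G_v$. Write
$z(v)=(c_0,\lambda_0)$ and $z(v_j)=(c_j,\lambda_j)$, and let
$\varepsilon_j\coloneqq|z(v_j)-z(v)|>0$. After passing to a subsequence,
\begin{equation}\label{eq:limit}
\varepsilon_j^{-1}(c_j-c_0,\lambda_j-\lambda_0)\to(\omega,\tau)\ne0.
\end{equation}
Given $u\in G_v$, let $u_j\in G_{v_j}$ have the same coordinate $y$. Then
$$
f_{\lambda_0}(u_j)-f_{\lambda_0}(u)
=\langle c_j-c_0+(\lambda_j-\lambda_0)u_j,e\rangle,
$$
and the lower bound for $|\partial_tf_{\lambda_0}|$ gives
\begin{equation}\label{eq:distance}
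|u_j-u|\le C_1\varepsilon_j,
\end{equation}
with $C_1$ independent of $u$ and $j$. The function
$h-\langle c_j,\cdot\rangle-\lambda_j$ vanishes at $u_j$ together with its
gradient. So its value at $u$ is $O(\varepsilon_j^2)$. That value is
$\langle c_0-c_j,u\rangle+\lambda_0-\lambda_j$. Dividing by $\varepsilon_j$,
we find that $\langle\omega,u\rangle+\tau=0$ on $G_v$. As $G_v$ has
dimension $d-1$, this equation defines a hypersphere, in which $G_v$ is
open.
\end{proof}

\begin{proposition}\label{prop:leaves}
Every leaf is a hypersphere.
\end{proposition}

\begin{proof}
Let $G$ be the leaf through $u_0$. By Lemma~\ref{lem:plaque} and
connectedness, $G$ is an open subset of a hypersphere $\Sigma$. It is also
closed in $\Omega$. So it is enough to show that the operator norm $|N|$
has a positive lower bound on $G$.

We keep the notation of the last proof, with $v=u_0$, and let
$G_j\subset\Sigma_j$ be the leaf through $v_j$ and the hypersphere which
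contains it. Write $\Sigma_j=\{a_j=0\}$, where $a_j$ is an affine function
whose gradient has length $1$. By \eqref{eq:distance},
$|a_j|\le C_1\varepsilon_j$ on the open subset $G_{u_0}$ of $\Sigma$. The
restrictions of affine functions to $\Sigma$ form a finite dimensional
space, on which the suprema over $G_{u_0}$ and over $\Sigma$ are equivalent
norms. Also, the radii of $\Sigma_j$ are bounded below. Consequently, for
large $j$, each $u\in\Sigma$ has a point $w_j\in\Sigma_j$ with
$$
|w_j-u|\le C_2\varepsilon_j,
$$
where $C_2$ is independent of $u$ and $j$. In particular
$\Sigma_j\to\Sigma$.

Now fix $u\in G$, and cover a path in $G$ from $u_0$ to $u$ by finitely
many boxes. Passing from one box to the next, we see that for large $j$
the leaf $G_j$ contains one of the graphs in the box about $u$, and that
these graphs converge to the one through $u$. So $G_j$ contains the part
of $\Sigma_j$ in a fixed neighborhood of $u$. Hence $w_j\in G_j$ for large
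$j$, and
\begin{align*}
c_j-c_0+(\lambda_j-\lambda_0)w_j
&=\bigl(x(w_j)-\lambda_0w_j\bigr)-\bigl(x(u)-\lambda_0u\bigr)\\
&=N(u)(w_j-u)+o(\varepsilon_j).
\end{align*}
By \eqref{eq:limit}, it follows that $|\omega+\tau u|\le C_2|N(u)|$. But
$|\omega+\tau u|^2=|\omega|^2-\tau^2$ on $\Sigma$, and this constant is
positive because $\Sigma$ has positive radius.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canal}]
Let $h\in\C^2$ be the support function of $K$. If $K$ has $k$-brightness
$1$, then Theorem~\ref{thm:general} shows that $h$ is quasi-umbilical and
$\lambda^k=1+\rho$, where $\rho$ is odd. So $\lambda^k+(\lambda^-)^k=2$,
and $K$ is a canal body by Proposition~\ref{prop:leaves}.

Conversely, let $K$ be a canal body with $\lambda^k+(\lambda^-)^k=2$. Then
$h$ and $h^-$ are quasi-umbilical. We claim that $N$ and $N^-$ have the
same kernel wherever both are nonzero. Suppose that this fails at $u_0$.
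Put $r\coloneqq\lambda(u_0)$, and let $\Sigma^-$ be the leaf of $h^-$
through $u_0$. Since $\lambda^-$ is constant on $\Sigma^-$, we have
$\lambda=r$ there. The tangent space of $\Sigma^-$ at $u_0$ is
$\ker N^-(u_0)$, which differs from $\ker N(u_0)=\ker df_r(u_0)$. So $f_r$
takes all values near $f_r(u_0)$ on $\Sigma^-\cap Q'$. Hence the graphs
$G_v$, $v\in\Sigma^-\cap Q'$, cover a neighborhood of $u_0$. By
Lemma~\ref{lem:plaque}, $\lambda=r$ on this neighborhood. This contradicts
Proposition~\ref{prop:calculus}(ii), and proves the claim.

Let $f\coloneqq h_\varphi$ for $\varphi(t)=t^k$. By the claim,
$$
L_{f+f^--2}=k\lambda^{k-1}N+k(\lambda^-)^{k-1}N^-
$$
has rank at most $1$. So it vanishes, by Lemma~\ref{lem:rank-one}. Since
$L_h^k=g^{k-1}L_f$, we get $L_h^k+(L_h^-)^k=2g^k$. By
Lemma~\ref{lem:equation}, $K$ has $k$-brightness $1$.
\end{proof}

\section{Examples}\label{sec:examples}

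A canal body is a body of revolution when the centers of its spheres lie
on a line. Here we let the centers follow a twisted curve. Then we replace
the spheres by homothets of another body. Both constructions are explicit,
and use only \eqref{eq:power} and Lemma~\ref{lem:equation}.

\begin{theorem}\label{thm:examples}
Let $n\ge4$ and $1\le k\le n-1$. There are real analytic, positively curved
convex bodies in $\R^n$ which have constant $k$-brightness and are
preserved by no isometry other than the identity.
\end{theorem}

\begin{proof}
Let $e_1,\dots,e_n$ be the standard basis, and put
$$
\omega(t)\coloneqq e_1+\delta\sum_{j=1}^{n-1}t^{2j}e_{j+1},
$$
with $\delta>0$ so small that $|\omega|<2$ and $|\omega'|<1$ on $[-2,2]$.
For each $u\in\Sph^d$ the equation $t=\langle u,\omega(t)\rangle$ has
exactly one solution $t=t(u)$ in $(-2,2)$. This function is real analytic,
nonconstant and odd. Its gradient is $(\omega-tu)/b$, where
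$b\coloneqq1-\langle u,\omega'(t)\rangle$. Both $b$ and $dt\otimes dt$ are
even in $u$. For small $\varepsilon>0$, define
$$
\lambda(t)\coloneqq(1+\varepsilon t^3)^{1/k},\qquad
c(t)\coloneqq-\int_0^t\frac{\lambda'(s)}{s}\,\omega(s)\,ds,
$$
and let $h(u)\coloneqq\langle c(t(u)),u\rangle+\lambda(t(u))$. These
functions are real analytic. Since $\langle c',u\rangle+\lambda'=0$ at
$t=t(u)$, we have $x_h=c+\lambda u$. Therefore
$$
L_h=\lambda g-\frac{\lambda'}{t}\,b\,dt\otimes dt.
$$
This is positive definite for small $\varepsilon$, so $h$ is the support
function of a real analytic, positively curved body $K$. By
\eqref{eq:power},
$$
L_h^k=g^k+\varepsilon g^{k-1}\bigl(t^3g-3tb\,dt\otimes dt\bigr).
$$
The last term is odd. By Lemma~\ref{lem:equation}, $K$ has $k$-brightness
$1$.

An isometry which preserves $K$ permutes the spheres of curvature of
multiplicity at least $n-2$. These have centers $c(t)$ and radii
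$\lambda(t)$. As $\lambda$ is strictly increasing, the isometry fixes
$c(t)$ for all $t$ in an interval. The coordinates of $\omega$ are linearly
independent polynomials, so these points lie in no hyperplane. Hence the
isometry is the identity.
\end{proof}

Aleksandrov's projection theorem \cite{gardner} states that a centrally
symmetric body is determined up to translation, among centrally symmetric
bodies, by any one of its projection functions. For $k=n-1$, Gardner and
Vol\v ci\v c \cite{gardner-volcic} showed that only parallelotopes are
determined among all convex bodies. Firey's examples show that the ball is
not so determined for any $k$. The same is true of every smooth,
positively curved, centrally symmetric body, and indeed one such piece of
boundary is enough.

\begin{theorem}\label{thm:nonunique}
Let $n\ge3$, $1\le k\le n-1$, and $K_0\subset\R^n$ be a centrally symmetric
convex body. Suppose that its support function is $\C^2$ near some point at
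which the principal radii are positive. Then there is a convex body which
has the same $k$th projection function as $K_0$ and is not centrally
symmetric.
\end{theorem}

\begin{proof}
Assume that $K_0=-K_0$, with support function $h_0$. Let $u_0$ be the given
point, and put $x_0\coloneqq x_{h_0}$, $L_0\coloneqq L_{h_0}$ and
$q\coloneqq x_0(u_0)$. The odd function
$$
t(u)\coloneqq\langle q,u\rangle/h_0(u)
$$
maps $\Sph^d$ onto $[-1,1]$. The set $\{t=1\}$ consists of the unit normals
of $K_0$ at $q$, so it is connected. It contains $u_0$ as an isolated point,
because $L_0(u_0)$ is positive definite. Thus $\{t=1\}=\{u_0\}$. So, for
small $\delta>0$, $h_0$ is $\C^2$ and $L_0$ is positive definite on
$U\coloneqq\{|t|>1-\delta\}$.

Let $\psi\ne0$ be a smooth odd function on $\R$ with compact support in
$\{1-\delta<|s|<1\}$. For small $\varepsilon>0$, define
$$
\lambda\coloneqq(1+\varepsilon\psi)^{1/k},\qquad
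\gamma(t)\coloneqq-\int_0^t\frac{\lambda'(s)}{s}\,ds,\qquad
h\coloneqq\lambda(t)h_0+\gamma(t)\langle q,\cdot\rangle.
$$
Outside a compact subset of $U$, the function $h-h_0$ is locally linear. On
$U$ we have $x_h=\lambda x_0+\gamma q$ and $\nabla t=(q-tx_0)/h_0$, whence
$$
L_h=\lambda L_0-\frac{\lambda'}{t}\,h_0\,dt\otimes dt.
$$
For small $\varepsilon$ this is positive definite on $U$. So the homogeneous
extension of $h$ is locally convex on $\R^n\setminus\{0\}$, and $h$ is the
support function of a convex body $K$. By \eqref{eq:power},
$$
L_h^k=L_0^k+\varepsilon L_0^{k-1}
\Bigl(\psi L_0-\frac{\psi'}{t}\,h_0\,dt\otimes dt\Bigr)
$$
on $U$, and the last term is odd. By Lemma~\ref{lem:equation}, $K$ and $K_0$
have the same $k$th projection function. If $K$ had a center, then $L_h$
would be even. Restricting it to $\ker dt$, we would get
$\lambda(t)=\lambda(-t)$, and so $\psi=0$.
\end{proof}

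\end{document}
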